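# Exact boundary controllability of entropy solutions of genuinely nonlinear systems of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a sign condition on the second derivatives of the flux under which a genuinely nonlinear $n\times n$ system can be driven from any small $BV$ state to equilibrium in finite time. For $2\times2$ systems the condition is also necessary, apart from a borderline case. Thus the Bressan–Coclite obstruction is generically the only one. For $2\times2$ systems we also prove controllability from a single end, with a reflecting condition at the other end, in the time of the linear theory. In particular, an isentropic gas with small $BV$ data in a closed tube can be brought exactly to rest by one piston.

## 1. Introduction

Consider
$$u_t+f(u)_x=0,\qquad 0<x<L, \tag{1.1}$$
with $f$ smooth near $\bar u\in\mathbb R^n$. We assume that $Df$ has nonzero eigenvalues $\lambda_1<\dots<\lambda_n$ and that all fields are genuinely nonlinear. Normalize the eigenvectors by $\nabla\lambda_i\cdot r_i=1$ and $l_i\cdot r_j=\delta_{ij}$, and set
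$$F_{ijk}=l_i\cdot D^2f(r_j,r_k)\quad\text{at }\bar u .$$

An *entropy solution* is a weak solution in $C([0,T];L^1)\cap L^\infty(0,T;BV)$ whose jumps satisfy the Lax inequalities at almost every point of the jump set. At small amplitude it satisfies the entropy inequality for any uniformly convex entropy. Write $\|v\|_{BV}=\sup|v|+\mathrm{TV}\,v$.

**Definition.** System (1.1) is *null controllable at $\bar u$ in time $T$* if for every $\varepsilon_0>0$ there is $\delta>0$ with the following property. Whenever $\|u_0-\bar u\|_{BV}\le\delta$, there is an entropy solution with
$$u(0)=u_0,\qquad u(T)=\bar u,\qquad \sup_t\|u(t)-\bar u\|_{BV}\le\varepsilon_0,$$
whose traces at the controlled ends are $\varepsilon_0$-close to $\bar u$ in $BV(0,T)$. These traces provide the controls. Both ends are controlled unless stated otherwise.

### Previous results

For small $C^1$ data, controllability holds for general systems (Li and Rao [9]). For entropy solutions the situation is different.

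Bressan and Coclite [4] proved asymptotic stabilization for general systems, and Ancona and Marson [2] studied stabilization from one end. However, [4] also shows that finite-time controllability fails for the $2\times2$ systems in which two merging shocks of either family produce a shock of the other family.

Finite-time results for systems have relied on special structure:

- Ancona and Coclite [1] treated Temple systems.
- Glass [6, 7] treated the isentropic and the non-isentropic polytropic Euler equations, with controls at both ends.
- Li and Yu [10, 11] obtained control from $x=L$, also with small sources, when all negative fields are linearly degenerate.

To my knowledge, there was no positive result for an open class of fluxes with waves in both directions, and no one-sided result even for the $p$-system.

### New results

**Theorem 1.** Suppose that for some $k$ with $\lambda_k(\bar u)>0$ there are $\alpha_k,\dots,\alpha_n\ge0$ such that
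$$\sum_{j\ge k}\alpha_j\,\frac{F_{ijk}}{|\lambda_j(\bar u)-\lambda_i(\bar u)|}>0\qquad\text{for every }i<k. \tag{S}$$
Then (1.1) is null controllable at $\bar u$ in some time $T$.

By the reflection $x\mapsto-x$, which preserves $F_{ijk}$, the same holds if $\lambda_k(\bar u)<0$, with the sum over $j\le k$ and the inequality for every $i>k$.

Condition (S) is open in the $C^2$ topology. It holds, for instance, if $\lambda_n>0$ and $F_{inn}>0$ for all $i<n$. This says that two weak $n$-shocks produce rarefactions in all other families when they merge.

**Theorem 2.** Let $n=2$, $\lambda_1<0<\lambda_2$ and $T_i=L/|\lambda_i(\bar u)|$.

(a) Suppose $F_{211}>0$. Let $b$ be a smooth scalar function with $b(\bar u)=0$ and $\nabla b\cdot r_i(\bar u)\neq0$ for $i=1,2$. Then (1.1), with the fixed condition $b(u(t,0+))=0$, is null controllable from $x=L$ in every time $T>T_1+T_2$.

(b) If $F_{211}>0$ and $F_{122}>0$, then (1.1) is null controllable from both ends in every time $T>\max(T_1,T_2)$.

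These are the minimal times of the linearized problems. The time in (a) is the one obtained in [10, 11] under linear degeneracy.

**Corollary 3.** Let $n=2$, $\lambda_1<0<\lambda_2$ and $\max(F_{211},F_{122})\ne0$. The following are equivalent.

1. The system is null controllable at $\bar u$ in some time.
2. It is null controllable from a suitable single end in every time $T>T_1+T_2$, with any condition as in Theorem 2(a) at the other end.
3. $\max(F_{211},F_{122})>0$.

*Proof.* Theorem 2(a) and its mirror image give $3\Rightarrow2\Rightarrow1$, if in 1 we only require smallness of $\|u(t)-\bar u\|_{BV}$. Theorem 1 gives $3\Rightarrow1$ in the full sense. So it suffices to show that even the weaker property fails when both coefficients are negative.

Differentiating $Df\,r_j=\lambda_jr_j$ gives
$$F_{ijk}=(\lambda_j-\lambda_i)\,l_i\cdot(Dr_j\,r_k)\qquad(i\ne j). \tag{1.2}$$
Orient the plane so that $r_1\wedge r_2<0$. Then $F_{211},F_{122}<0$ means $r_i\wedge(Dr_i\,r_i)<0$ for $i=1,2$. Under this hypothesis, [4, Theorem 2] provides data of arbitrarily small variation for which every entropy solution of small variation has a dense set of shocks at all times. These data can be placed arbitrarily close to $\bar u$. ∎

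I do not claim that (S) is necessary for $n\ge3$.

### Examples

*Gas dynamics.* For the genuinely nonlinear $p$-system and the subsonic isentropic Euler or Saint-Venant equations, $F_{211}=F_{122}=1$. Zero velocity at a wall is an admissible condition $b$.

*Planar isentropic magnetohydrodynamics.* In Lagrangian form this is the $4\times4$ system $U_t=V_x$, $V_t=\nabla W(U)_x$. Here $U=(v,vB)$, $W=E(v)+U_2^2/(2v)$, and $-E'=p=v^{-\gamma}$ with $\gamma\ge1$. Assume $B\ne0$.

Write the slow and fast eigenvectors of $W''$ as $e_a=(-1,d_a-B)$, $a\in\{s,f\}$. Then $W''(e_s,e_f)=0$ gives $d_sd_f=vp'$. Hence
$$W'''(e_a,e_a,e_a)=p''+\frac{3d_a^2}{v^2}>0,\qquad W'''(e_s,e_f,e_f)=p''+\frac{2p'}v+\frac{d_f^2}{v^2}>0 .$$
The first inequality gives genuine nonlinearity. If the $i$-th field corresponds to $e_a$, then $F_{i44}$ has the sign of $W'''(e_a,e_a,e_a)\,W'''(e_a,e_f,e_f)$. So Theorem 1 applies at every such state.

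### Method

Following Glass [6, 7], we send across the interval a shock much stronger than the data, and use incoming compression waves to cancel the shocks that cross it. Solving sideways comes from [9–11]. The $L^1$ wave estimates are in the style of John and Hörmander [8].

Instead of tracking fronts behind the strong shock, we make the solution there monotone in every wave component, and hence locally Lipschitz. Two difficulties arise.

- For $n\ge3$, interactions destroy monotonicity, and the control must compensate for them in advance. We achieve this by a fixed point argument for an inequality (Section 4).
- In Theorem 2 the strong shock is reflected, and waves bounce infinitely often near the reflection point. We handle this with scale-invariant estimates (Section 6).

## 2. The strong shock and the solution ahead of it

Let $(\bar u^-,\bar u^+)$ be a Lax $k$-shock with speed $\bar\Lambda>0$. Since $Df(\bar u^-)-\bar\Lambda$ is invertible, the Rankine–Hugoniot relations locally determine the left state as a smooth function $\mathcal U(v,\Lambda)$ of the right state and the speed.

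Let $\pi$ be the spectral projection of $Df(\bar u^+)$ onto $\mathrm{span}\{r_j(\bar u^+):j>k\}$. Call the shock *sweeping* if there are $p\in\operatorname{ran}\pi$ and $\alpha\in\mathbb R$ with
$$l_i(\bar u^-)\cdot D\mathcal U(\bar u^+,\bar\Lambda)(p,\alpha)>0\qquad(i=1,\dots,n). \tag{2.1}$$

**Lemma 4.** Under (S), every sufficiently weak $k$-shock with $\bar u^+=\bar u$ is sweeping.

*Proof.* We may assume that all $\alpha_j>0$. With eigenvectors evaluated at $\bar u^-$ and a suitable strength parameter $\varepsilon>0$,
$$\bar u^+=\bar u^--\varepsilon r_k+\tfrac12\varepsilon^2Dr_k\,r_k+O(\varepsilon^3).$$
The vector $e=D\mathcal U(p,\alpha)$ solves
$$(Df(\bar u^-)-\bar\Lambda)e=y:=(Df(\bar u^+)-\bar\Lambda)p+\alpha(\bar u^--\bar u^+).$$
Take $\alpha=2\alpha_k/\varepsilon$ and $p=\sum_{j>k}\alpha_jr_j(\bar u^+)/(\lambda_j(\bar u^+)-\bar\Lambda)$. Then
$$y=2\alpha_kr_k+\sum_{j>k}\alpha_jr_j-\varepsilon\sum_{j\ge k}\alpha_jDr_j\,r_k+O(\varepsilon^2).$$
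Thus $l_i\cdot y>0$ for $i\ge k$. By (1.2) and (S), $l_i\cdot y<0$ for $i<k$. These are the signs of $\lambda_i(\bar u^-)-\bar\Lambda$, so (2.1) holds. ∎

We use the following facts from the theory of non-characteristic boundary problems ([5, Theorem 2.2, Proposition 2.3 and their proofs]; see [3] for the Cauchy problem).

Let $\gamma'$ stay in a compact subinterval of $(\lambda_k(\bar u^+),\lambda_{k+1}(\bar u^+))$. On $x=\gamma(t)$ prescribe $n-k$ conditions whose differential is invertible on $\operatorname{ran}\pi$. For small $BV$ data there is an entropy solution on $x>\gamma(t)$, obtained by front tracking. It depends continuously in $L^1$ on the boundary data in $L^1$ and on $\gamma$ in $C^0$. Its $BV$ distance from $\bar u^+$, at fixed time or along a uniformly non-characteristic curve, is at most a constant times the size of the data. The same bounds hold for the approximations. If $k=n$, we simply use the Cauchy problem.

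Until the end of Section 4, fix a sweeping shock. The constants $c,C>0$ depend only on $f$, the shock, $p$ and $\alpha$. Let $\rho>0$ be small, let $\|u_0-\bar u^+\|_{BV}\le\rho^2$, and extend $u_0$ by $\bar u^+$.

Given a nondecreasing $\mu$ on $[-R,R]$ with $\mu(0)=0$ and $\mathrm{TV}\mu\le\rho$, put
$$\Lambda=\bar\Lambda+\alpha\mu,\qquad \gamma(t)=\int_0^t\Lambda,\qquad \Gamma=\{x=\gamma(t)\}.$$
Let $u^+$ be the solution to the right of $\Gamma$ with initial value $u_0$ and boundary condition $\pi(u^+-\bar u^+)=\mu p$. Write its trace on $\Gamma$ as
$$v=\bar u^++\mu p+h,$$
and extend $h$ by zero outside $(0,R)$.

**Lemma 5.** If $\mu^N\to\mu$ pointwise, then $h^N\to h$ in $L^1$. If $\mu$ is continuous, then $\|h\|_{BV}\le C\rho^2$.

*Proof.* The solutions converge in $L^1$. By the weak formulation, $f(v^N)-\Lambda^Nv^N\to f(v)-\Lambda v$ in distributions. The $v^N$ are bounded in $BV$, and $v\mapsto f(v)-\Lambda v$ is injective near $\bar u^+$. Hence $v^N\to v$ in $L^1$. The traces of front tracking approximations converge for the same reason, so it suffices to prove the bound for these.

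Let $V$ be the total strength of the fronts that hit $\Gamma$. Let $I$ be the sum of $|\sigma\sigma'|$ over interior interactions. Fronts of families $\le k$ are created only initially or in the interior, so $V\le C\rho^2+CI$.

The boundary emits total strength at most $C(V+\rho)$. The Glimm potential is initially $O(\rho^2)$. It increases by at most $C\rho$ times the emitted strength, and drops by at least $|\sigma\sigma'|/2$ at each interior interaction. Thus $I\le C\rho^2+C\rho V$, and so $V\le C\rho^2$.

A front of strength $\sigma$ hitting $\Gamma$ changes $h$ by $O(|\sigma|)$. A jump $\Delta\mu$ emits only families $>k$, and therefore changes $h=(1-\pi)(v-\bar u^+)$ by $O(\rho|\Delta\mu|)$. Finally $h(0+)=O(\rho^2)$. Summing gives the bound. ∎

## 3. Monotone solutions behind the shock

Let $h_\eta$ be the mollification of $h$ at scale $\eta$. Let $M$ be large, depending on $\eta$, and set
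$$\mathcal K=\Big\{m\in L^\infty(-R,R):\ 0\le m\le M,\ \int m\le\rho\Big\}.$$
For $m\in\mathcal K$ take $\mu(t)=\int_0^tm$ and define
$$g=\mathcal U(\bar u^++\mu p+h_\eta,\Lambda).$$
By (2.1) and Lemma 5,
$$\|g-\bar u^-\|_{BV}\le C\rho,\qquad |g'|\le CM,\qquad l_i(g)\cdot g'\ge cm-C|h_\eta'|. \tag{3.1}$$

To the left of $\Gamma$ we use the depth $s=\gamma(t)-x$ as the evolution variable. In the coordinates $(s,t)$ we solve
$$u_s+(\Lambda(t)-Df(u))^{-1}u_t=0,\qquad u|_{s=0}=g. \tag{3.2}$$
The speeds are $\nu_i=(\Lambda-\lambda_i(u))^{-1}$. Fix a small closed ball $\mathcal B$ around $\bar u^-$ on which the ranges of the $\nu_i$ are separated from each other, from $0$ and from $1/\Lambda$. Let $\nu^*>\max|\nu_i|$. Fix $S>0$ with $\nu^*S<R$, and for $\sigma\le S$ put
$$\Delta_\sigma=\{0\le s\le\sigma,\ |t|\le R-\nu^*s\}.$$
Lipschitz solutions of (3.2) exist locally and are unique on these trapezoids. Indeed, adjoining $\Lambda_s=0$ gives a smooth strictly hyperbolic system.

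Put $q_i=l_i(u)\cdot u_t$. A *monotone solution* is a Lipschitz solution $u:\Delta_\sigma\to\mathcal B$ with all $q_i\ge0$ almost everywhere.

For any Lipschitz solution, the forms $\theta_i=l_i(u)\cdot du$ satisfy
$$\theta_i=q_i(dt-\nu_i\,ds),\qquad \theta_j\wedge\theta_{j'}=(\nu_{j'}-\nu_j)\,q_jq_{j'}\,ds\wedge dt. \tag{3.3}$$
Exterior differentiation commutes with Lipschitz pullback, so $d\theta_i$ is a bounded combination of the $\theta_j\wedge\theta_{j'}$. That is,
$$\partial_sq_i+\partial_t(\nu_iq_i)=G_i=\sum_{j\ne j'}O(1)\,q_jq_{j'}. \tag{3.4}$$

Let $t=X_i(s,y)$ be the $i$-characteristic from $(0,y)$, followed until it leaves $\Delta_\sigma$. Put $J=\partial_yX_i$ and $\omega=q_iJ$. In the bi-Lipschitz coordinates $(s,y)$ we have $\theta_i=\omega\,dy$, so $\omega'=JG_i$. Also
$$\partial_t\nu_i=\nu_i^2\Big(\sum_j(\nabla\lambda_i\cdot r_j)q_j-\alpha m\Big).$$
Therefore, along almost every $i$-characteristic,
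$$\omega'=a_1\omega+JP,\qquad J'=\nu_i^2\omega+a_2J,\qquad q_i'=-\nu_i^2q_i^2+(a_1-a_2)q_i+P, \tag{3.5}$$
where
$$|a_1|+|a_2|\le C\Big(m+\sum_{j\ne i}|q_j|\Big),\qquad |P|\le C\sum\nolimits^{(i)}|q_jq_{j'}|.$$
Here $\sum^{(i)}$ runs over the pairs $j\ne j'$ with both indices different from $i$. Define
$$Q_i(y)=\int J\sum\nolimits^{(i)}q_jq_{j'}\,ds,$$
the integral being taken along that characteristic.

**Lemma 6.** For small $\rho$, every monotone solution has the following properties, with constants independent of $\rho,\eta,M,R,S,\sigma$.

(a) $|u-\bar u^-|\le C\rho$. The variation of $u$ is at most $C\rho$ on each line $s=\text{const}$ or $t=\text{const}$, and on each curve $x=\text{const}$ issuing from $s=0$. Moreover $\int Q_i\le C\rho^2$.

(b) $q_i\le C/(s+M^{-1})$ and $|u_s|\le C_0/s$. The constant $C_0$ can be taken the same for all weak shocks near $\bar u$.

(c) $Q_i\le C\rho M$ and $J\le C(1+SM)$.

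(d) $\omega(s,y)\ge\frac12q_i(0,y)-CQ_i(y)$.

*Proof.* (a) Let $\mathcal I=\sum_{j\ne j'}\iint_{\Delta_\sigma}q_jq_{j'}$. Consider a curve issuing from $s=0$ whose slope is separated from the range of $\nu_j$. Integrate the $j$-th equation (3.4) over the side from which the $j$-characteristics reach the curve, up to the final depth of the curve. All boundary terms except the one at $s=0$ are outflows. Hence
$$\int q_j\,ds\le C(\rho+\mathcal I) \tag{3.6}$$
along almost every $i$-characteristic with $i\ne j$, and along almost every curve $t=\text{const}$ or $x=\text{const}$.

From $\omega'=JG_i$ we also get $\int\sup_s\omega\,dy\le C(\rho+\mathcal I)$. Thus, for $i\neq j$,
$$\iint q_iq_j=\int\!\!\int\omega\, q_j\,ds\,dy\le C(\rho+\mathcal I)^2 .$$
The same holds at every smaller depth, so by continuity $\mathcal I\le C\rho^2$. Since $\int Q_i\le\mathcal I$, all of (a) follows. Exceptional curves are covered by lower semicontinuity of the variation.

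Since $|\nu_i|\ge c$, we have $\int m\,ds\le C\rho$ along characteristics. Consequently
$$\int\Big(|a_1|+|a_2|+\sum_{j\ne i}q_j\Big)ds\le C\rho. \tag{3.7}$$

(b) Let $Z=\max_i\operatorname{ess\,sup}\,(s+M^{-1})q_i$, which is finite. By (3.5) and (3.7), $Y=(s+M^{-1})q_i$ satisfies
$$Y'=\frac{Y-\nu_i^2Y^2}{s+M^{-1}}+\mathcal E,\qquad \int|\mathcal E|\,ds\le C\rho Z,\qquad Y(0)\le C.$$
The first term is nonpositive when $Y\ge\sup\nu_i^{-2}$. Hence $Z\le C+C\rho Z$, and so $Z\le C$.

The same argument for $Y=sq_i$, which starts at $0$, gives $sq_i\le\sup\nu_i^{-2}+C\rho$. Therefore
$$s|\nu_i|q_i\le|\bar\Lambda-\lambda_i(\bar u^-)|+C\rho.$$
Taking $C\rho\le1$ gives the uniform constant $C_0$.

(c) Let $A=\sup_s\omega$ on a given characteristic. By (3.5), $J\le C(1+sA)$. Estimate one factor in $Q_i$ by (b) and integrate the other by (3.7). This gives $Q_i\le C\rho(M+A)$. On the other hand $A\le CM+CQ_i$. Hence $A\le CM$, which proves (c).

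(d) This follows from the first equation of (3.5) and from (3.7). ∎

## 4. Choice of the control

By (3.1) and Lemma 6(d), monotonicity persists if $m$ dominates $|h_\eta'|$ and the $Q_i$. These quantities depend on $m$, and the $Q_i$ are defined only as far as a monotone solution exists. The next lemma resolves this circularity.

**Lemma 7.** Let $\Psi:\mathcal K\to L^\infty$ satisfy $0\le\Psi\le M/2$ and $\int\Psi\le\rho/2$. Suppose that, for weak-$*$ convergence,
$$m^N\rightharpoonup m,\quad \Psi(m^N)\rightharpoonup\Psi_\infty\quad\Longrightarrow\quad\Psi_\infty\le\Psi(m). \tag{4.1}$$
Then $m\ge\Psi(m)$ for some $m\in\mathcal K$.

*Proof.* Taking primitives identifies $\mathcal K$, with its weak-$*$ topology, with a compact convex subset of $C([-R,R])$. The sets
$$\Phi(m)=\{\tilde m\in\mathcal K:\tilde m\ge\Psi(m)\}$$
are nonempty, closed and convex.

We claim that $\Phi$ is lower semicontinuous. Let $m^N\rightharpoonup m$ and $\tilde m\in\Phi(m)$. Any subsequence has a further subsequence along which $\Psi(m^N)\rightharpoonup\Psi_\infty\le\tilde m$. Put $\psi=(\tilde m-\Psi_\infty)/(M-\Psi_\infty)\in[0,1]$. For $0<a<1$, the functions
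$$\Psi(m^N)+a\psi\,(M-\Psi(m^N))$$
lie between $\Psi(m^N)$ and $M$. They converge to $(1-a)\Psi_\infty+a\tilde m$, whose integral is less than $\rho$. So they belong to $\Phi(m^N)$ for large $N$. Letting $a\to1$ proves the claim.

By Michael's theorem [12], a lower semicontinuous map from a metric space to the nonempty closed convex subsets of a Banach space has a continuous selection. By Schauder's theorem, a continuous selection of $\Phi$ has a fixed point. ∎

**Proposition 8.** Let $T'>0$, let $\rho$ be small, and let $\|u_0-\bar u^+\|_{BV}\le\rho^2$. There is an entropy solution on $[0,T']\times[0,L]$ with initial value $u_0$, and a curve $\Gamma$ with $\gamma(0)=0$ and $|\gamma'-\bar\Lambda|\le C\rho$, such that:

- on the two sides of $\Gamma$ the solution is $C\rho$-close to $\bar u^\mp$ in $BV$, at fixed time and along $x=0$ and $x=L$;
- to the left of $\Gamma$ it is locally Lipschitz, with $|u_x|\le C_0/(\gamma(t)-x)$.

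*Proof.* Take $S=2\bar\Lambda T'$ and $R=T'+\nu^*S+1$. Then $\Delta_S$ covers the part of the rectangle to the left of $\Gamma$.

*Step 1: the map $\Psi$.* For $m\in\mathcal K$, let $\sigma(m)\in[0,S]$ be the largest depth of a monotone solution. It is attained, by Lemma 6(b). Compute the $Q_i$ on $\Delta_{\sigma(m)}$, with $Q_i=0$ if $\sigma(m)=0$. Put
$$\Psi(m)=K\Big(|h_\eta'|+\sum_iQ_i\Big)+\frac{\rho}{8R}.$$
Here $K$ is large in terms of the constants in (3.1) and Lemma 6(d). By Lemmas 5 and 6,
$$\int\Psi\le CK\rho^2+\frac\rho4,\qquad \Psi\le \frac{CK\rho^2}{\eta}+CK\rho M+\frac{\rho}{8R}.$$
The bounds required in Lemma 7 hold if we first take $\rho$ small, independently of $\eta$, and then $M$ large.

*Step 2: verification of (4.1).* Let $m^N\rightharpoonup m$. Then $\mu^N\to\mu$ uniformly, and $h^N_\eta\to h_\eta$ in $C^1$ by Lemma 5.

Pass to a subsequence along which $\sigma(m^N)\to\sigma_\infty$. The solutions $u^N$ are uniformly Lipschitz. A further subsequence converges uniformly to a monotone solution for $m$ on $\Delta_{\sigma_\infty}$. Hence $\sigma_\infty\le\sigma(m)$, and by uniqueness the limit is a restriction of the maximal solution.

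The feet $y_i^N(s,t)$ of the characteristics also converge uniformly. By (3.3), each product $q_jq_{j'}$ with $j\ne j'$ is a combination of $2\times2$ minors of $\nabla u$, with coefficients continuous in $(u,\Lambda)$. Such minors are weakly continuous. For continuous $\varphi$ we obtain
$$\int\varphi\,Q_i^N\,dy=\iint_{\Delta_{\sigma(m^N)}}\varphi(y_i^N)\sum\nolimits^{(i)}q^N_jq^N_{j'}\ \longrightarrow\ \iint_{\Delta_{\sigma_\infty}}\varphi(y_i)\sum\nolimits^{(i)}q_jq_{j'} .$$
For $\varphi\ge0$ the limit is at most $\int\varphi\,Q_i$. This proves (4.1).

*Step 3: the solution reaches depth $S$.* Choose $m\ge\Psi(m)$ by Lemma 7. By (3.1), Lemma 6(d) and the choice of $K$, we have $\omega\ge c\rho/R$ for every family. By Lemma 6(c), all $q_i$ have a positive lower bound. This bound also holds on the line $s=\sigma(m)$, by weak continuity in $s$, or directly by (3.1) if $\sigma(m)=0$.

If $\sigma(m)<S$, local existence extends the Lipschitz solution. By (3.5), the extension remains monotone for a short interval. This contradicts maximality, so $\sigma(m)=S$.

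*Step 4: the limit $\eta\to0$.* Along a subsequence the functions $\mu$ converge pointwise, by Helly's theorem. The solutions $u^+$ and their traces converge by Lemma 5. Since $\|h_\eta-h\|_{L^1}\le C\eta$, the data $g$ converge in $L^1(0,R)$ to $\mathcal U(v,\Lambda)$.

By Lemma 6(b), a subsequence of the monotone solutions converges locally uniformly in $s>0$. By Lemma 6(a), $\|u(s,\cdot)-g\|_{L^1}\le C\rho s$ uniformly in $\eta$. So the limit has trace $\mathcal U(v,\Lambda)$ on $\Gamma$.

Thus the Rankine–Hugoniot relations hold almost everywhere on $\Gamma$. The Lax inequalities hold because the states and the speed are close to those of the original shock. The estimates pass to the limit. ∎

**A variant for $n=k=2$.** Let $u^+$ be a fixed front tracking limit with data of size $O(\rho^2)$, defined at least for $t>-t_0$, $x<0$. We now use the part of $\Gamma$ that ends at the origin. Let $h$ be the trace of $u^+-\bar u^+$ on $\Gamma$ for $-t_0<t<0$, and zero otherwise. Then $\|h\|_{BV}\le C\rho^2$, and $h$ depends continuously on $\mu$ as in Lemma 5.

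Schauder's theorem gives $m=K|h_\eta'|$, so $q_i(0,\cdot)\ge0$. Since $n=2$, we have $P=0$ in (3.5), and the signs of the $q_i$ persist. The monotone solution therefore exists on $\Delta_S$, and Step 4 applies. In this variant *the approximate data $g$ are constant for $t\ge\eta$*.

## 5. Proof of Theorem 1

We use the standard sideways problem
$$u_x+Df(u)^{-1}u_t=0,\qquad u(t,0)=a(t)\quad(t\in\mathbb R).$$
There are $\theta_0,A>0$ such that, if $|a-\bar u|+|a'|\le\theta_0$, it has a unique Lipschitz solution on $0\le x\le L$, and all characteristics cross this strip in time less than $A$.

The variation of this solution along $t=\text{const}$ and along $x=L$ is at most $C\,\mathrm{TV}a$. Indeed, as in (3.4), the components $q_i=l_i\cdot u_t$ satisfy
$$\partial_x|q_i|+\partial_t(|q_i|/\lambda_i)\le C\theta_0\sum_j|q_j|.$$
Gronwall's inequality and integration over half-strips give the bounds.

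Take a sweeping shock of small strength $\varepsilon$ from Lemma 4. Since $C_0$ is uniform, there is $T_0$, independent of $\varepsilon$, such that the solutions of Proposition 8 are Lipschitz with $|u_t|\le\theta_0/2$ for $t\ge T_0$. Apply the proposition with $T'=T_0+2A$, and with $\rho$ so small that $C\rho\le\varepsilon$.

Let $a$ be the continuous function that is constant before $T_0$, equals $u(\cdot,0)$ on $[T_0,T']$, is affine on $[T',T'+1]$, and equals $\bar u$ afterwards. By finite speed of propagation, the sideways solution agrees with $u$ at time $T_0+A$ and equals $\bar u$ at time $T=T'+1+A$.

Switch to the sideways solution at time $T_0+A$. All the required $BV$ norms are $O(\varepsilon)$, and $T$ does not depend on $\varepsilon$. ∎

## 6. Proof of Theorem 2

Use Riemann invariants $(w,z)$ vanishing at $\bar u$, with $\partial_w\lambda_1=\partial_z\lambda_2=1$ there. Lipschitz solutions are characterized by
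$$w_t+\lambda_1w_x=0,\qquad z_t+\lambda_2z_x=0.$$
The boundary condition reads $z=\beta(w)$, with $\beta(0)=0$ and $\kappa=\beta'(0)\neq0$. Put
$$c_i=1/|\lambda_i(\bar u)|,\qquad \xi_1=t+c_1x,\qquad \xi_2=t-c_2x.$$

For (a), fix $\tau>0$ with $3\tau<(c_1+c_2)L$ and $(c_1+c_2)L+5\tau<T$. Shift time so that the initial time is $-t_0$, where $t_0=c_1L+\tau$. It suffices to construct a solution with $(w,z)=0$ for $t\ge c_2L+4\tau$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\tau]$ and to $0$ on $[2\tau,\infty)$. In this section the constants are independent of the small parameter $\varepsilon$. We choose $\rho$ last, so that the $O(\rho)$ errors of Section 4 are at most $\varepsilon^3$.

### 6.1. The incoming shock

Extend $u_0$ by $\bar u$ and solve the problem on $x>0$ with $b(u)=0$. Since $F_{211}>0$, the 1-shock from $(0,0)$ to $(-\varepsilon,O(\varepsilon^3))$ is sweeping after reflection in $x$.

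The variant in Section 4 gives a 1-shock $\Gamma$ ending at the origin, with this solution on its left. On $\Gamma$ we have $\xi_1=O(\varepsilon)$, so $\Gamma$ enters through $x=L$ after the initial time.

To its right we have a locally Lipschitz solution $(w^c,z^c)=(-\varepsilon,0)+O(\varepsilon^3)$ with
$$w^c_x\le0,\qquad 0\le z^c_x\le\frac{C}{x-\gamma(t)}. \tag{6.1}$$
The data on the continuation of $\Gamma$ to $t>0$ equal a constant $(w_*,z_*)$. Following characteristics, we find that

- $w^c=w_*$ wherever $t>0$ or $\xi_1\ge\tau/4$;
- $z^c=z_*$ in the sector $0\le x<\lambda_2(w_*,z_*)t$.

We will modify this solution on $E=\{0\le x\le L,\ \xi_1\ge\tau/2\}$. Let $\mathcal W$ be the set of functions on $E$ with
$$\operatorname{Lip}w\le\varepsilon^{1/2},\qquad |w+\varepsilon\chi(\xi_1)|\le\varepsilon^{3/2},\qquad w=w_*\ \text{ for }\xi_1\le3\tau/4 .$$

**A scalar problem.** Let $w\in\mathcal W$. Parametrize the inflow boundary $\{\xi_1=\tau/2\}\cup\{x=0\}$ of $E$ by $y=\xi_2$. Prescribe there data $z_0=O(\varepsilon)$ with $-C\le z_0'\le C\varepsilon$.

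Along the characteristics of $z_t+\lambda_2(w,z)z_x=0$, the quantity $J=\partial t/\partial y$ starts at $1+O(\varepsilon)$ and satisfies $dJ/dx\ge-C\varepsilon^{1/2}|J|-C\varepsilon$. Hence $J\ge1/2$. So there is a unique Lipschitz solution $z=\mathcal Z[w]$. It depends continuously on $w$ and satisfies
$$|\nabla z|\le C,\qquad z_x\ge-C\varepsilon. \tag{6.2}$$

All sets of functions below are convex and compact for locally uniform convergence, so the Schauder–Tychonoff theorem applies to them.

### 6.2. Reflection as a rarefaction: $\kappa>0$

Here $\beta(w_*)<z_*$. Insert at the origin the centered 2-rarefaction from $(w_*,\beta(w_*))$ to $(w_*,z_*)$, and keep the resulting solution for $\xi_1\le\tau/2$.

For $w\in\mathcal W$, let $z=\mathcal Z[w]$ have the data inherited on $\xi_1=\tau/2$ and the data $\beta(w_*\chi(t))$ on $x=0$. Define $\tilde w$ by transporting $w_*\chi(t)$ from $x=0$ with speed $\lambda_1(w,z)$, and put $\tilde w=w_*$ for $\xi_1\le3\tau/4$.

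This speed is uniformly Lipschitz, and $\xi_1$ changes by $O(\varepsilon)$ along its characteristics. Hence $\operatorname{Lip}\tilde w\le C\varepsilon$ and $|\tilde w+\varepsilon\chi(\xi_1)|\le C\varepsilon^2$. So $w\mapsto\tilde w$ maps $\mathcal W$ continuously into itself.

A fixed point solves the system and the boundary condition. It has $w=0$ for $\xi_1\ge3\tau$ and $z=0$ for $\xi_2\ge3\tau$. Its $BV$ norms are $O(\varepsilon)$, by the one-sided bounds (6.1) and (6.2).

### 6.3. Reflection as a shock: $\kappa<0$

We seek a 2-shock $\Sigma=\{t=\zeta(x)\}$ from the origin, with states $(w^+,z^+)$ below it and $(w^-,z^-)$ above it. The shock conditions are
$$z^->z^+,\qquad w^--w^+=H(w^+,z^+,z^-),\qquad 1/\zeta'=\Lambda_2(w^+,z^+,z^-).$$
Here $H$ is a smooth multiple of $(z^--z^+)^3$, and
$$\Lambda_2=\lambda_2\big(w^+,\tfrac12(z^-+z^+)\big)+O(|z^--z^+|^2).$$

Put
$$D=\{0\le x\le L,\ t\ge c_2x/2,\ t>0\},\qquad \chi_0(x)=\chi((c_1+c_2)x),$$
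$$\Lambda^0(x)=\lambda_2\big(-\varepsilon\chi_0(x),|\kappa|\varepsilon/2\big).$$
Let $\mathcal X$ be the set of quadruples $(w^+,w^-,z^-,\zeta)$, with $w^+\in\mathcal W$ and $w^-,z^-$ defined on $D$, such that
$$|w^-+\varepsilon\chi(\xi_1)|\le\varepsilon^{3/2},\qquad |\nabla w^-|\le\varepsilon^{3/4}(1+\varepsilon/t), \tag{6.3}$$
$$|z^-|\le2|\kappa|\varepsilon,\qquad \big|z^--|\kappa|\varepsilon\big|\le\varepsilon^{4/3}\ \text{ for }\xi_2\le\tau/2,\qquad |\nabla z^-|\le\varepsilon^{1/2}(1+1/t), \tag{6.4}$$
$$\zeta(0)=0,\qquad |1/\zeta'-\Lambda^0|\le\varepsilon^{5/4}. \tag{6.5}$$
This set is nonempty, convex and compact.

For an element of $\mathcal X$, let $z^+=\mathcal Z[w^+]$ have the data of $z^c$. Extend $(w^+,z^+)$ by $(w^c,z^c)$ outside $E$. By (6.1) and (6.2), $z^+=O(\varepsilon^3)$ and $|\nabla z^+|\le C(1+1/t)$ on $D$. We now define a new element of $\mathcal X$.

**The new curve.** Let $\tilde\zeta(0)=0$, and let $1/\tilde\zeta'$ be the value of $\Lambda_2$ on $\Sigma$. This value is $\Lambda^0+O(\varepsilon^{4/3})$, so (6.5) holds for $\tilde\zeta$.

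**The new $w^\pm$.** Let $H(x)$ be the value of $H$ on $\Sigma$. Then $|H|\le C\varepsilon^3$ and $|H'|\le C\varepsilon^2/x$. Put
$$W^+=\chi_0w_*-(1-\chi_0)H,\qquad W^-=\chi_0(w_*+H).$$
Then
$$W^--W^+=H,\qquad |(W^+)'|\le C\varepsilon,\qquad |(W^-)'|\le C(\varepsilon+\varepsilon^2/x).$$

Let $\tilde w^\pm$ equal $W^\pm(x_1)$ on the characteristic of speed $\lambda_1(w^\pm,z^\pm)$ through $(\zeta(x_1),x_1)$. On characteristics passing above the end of $\Sigma$, use $W^\pm(L)$. For $\xi_1\le3\tau/4$ put $\tilde w^+=w_*$, which is consistent with $W^+$.

Since $\xi_1$ changes by $O(\varepsilon)$ along these characteristics, $\tilde w^\pm=-\varepsilon\chi(\xi_1)+O(\varepsilon^2)$. On $E$ the speed is uniformly Lipschitz, so $\operatorname{Lip}\tilde w^+\le C\varepsilon$. Hence $\tilde w^+\in\mathcal W$.

On a 1-characteristic in $D$ that meets $\Sigma$, the time $t$ is comparable to $x_1$ and the length is $O(x_1)$. The integral of $|\nabla(w^-,z^-)|$ along it is therefore bounded, and so $|\nabla x_1|\le C$. Thus $|\nabla\tilde w^-|\le C(\varepsilon+\varepsilon^2/t)$, and (6.3) holds for $\tilde w^-$.

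**The new $z^-$.** From a point $(t,x)\in D$ with $d=t-\zeta(x)\ge0$, follow the characteristic of speed $\lambda_2(w^-,z^-)$ backward. We claim that it stays above $\Sigma$ and reaches $x=0$ at a time
$$t_1\ge c\,\varepsilon\, t. \tag{6.6}$$

Along this characteristic, $t-\zeta(x)$ changes by $O(\varepsilon)$. If $d\ge\frac12\varepsilon^{1/2}$, then $t_1\ge d/2$ and $t\le d+C$, which gives the claim.

Otherwise the characteristic stays within $\varepsilon^{1/2}$ of $\Sigma$. There (6.3)–(6.5) give $\lambda_2(w^-,z^-)-1/\zeta'\ge c\varepsilon$. Hence $t_1\ge d+c\varepsilon x$, while $t\le d+Cx$. This proves (6.6).

Put $\tilde z^-(t,x)=\beta(w^-(t_1,0))$ above $\Sigma$, and extend it below $\Sigma$ as a constant in $t$. By (6.6), along the characteristic,
$$\int|\nabla(w^-,z^-)|\,dt\le C\varepsilon^{1/2}\big(1+|\log\varepsilon|\big)\le1 .$$
So $|\nabla t_1|\le C$, and
$$|\nabla\tilde z^-|\le C\varepsilon^{3/4}(1+\varepsilon/t_1)\le C\varepsilon^{3/4}(1+1/t).$$
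Also $|\tilde z^-|\le|\kappa|\varepsilon+C\varepsilon^{3/2}$. Where $\xi_2\le\tau/2$ we have $t_1\le\tau$, and hence $\tilde z^-=|\kappa|\varepsilon+O(\varepsilon^{3/2})$. Thus (6.4) holds for $\tilde z^-$.

**Conclusion.** We have defined a map of $\mathcal X$ into itself. It is continuous, because the characteristic speeds are uniformly Lipschitz away from the origin, and by dominated convergence for $\tilde\zeta$.

At a fixed point, both pairs $(w^\pm,z^\pm)$ solve the system on their sides of $\Sigma$. The curve $\Sigma$ is an admissible 2-shock, and $z^-=\beta(w^-)$ on $x=0$.

Since $W^-=0$ where $\chi_0=0$, we have $w^-=0$ for $\xi_1\ge3\tau$. Hence $z^-=0$ for $\xi_2\ge4\tau$. So the solution equals $\bar u$ for $t\ge c_2L+4\tau$.

Above $\Sigma$ we have $x\le Ct$. Therefore (6.1)–(6.4) bound the $BV$ norms, at fixed time and along $x=L$, by $C\varepsilon^{1/2}$. This proves (a).

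### 6.4. Two controls

Translate the interval to $[-L_-,L_+]$, where
$$L_+=\frac{c_2L}{c_1+c_2},\qquad L_-=\frac{c_1L}{c_1+c_2}.$$
Take $\tau$ small, and start at time $-t_0$, where $t_0=c_1L_++\tau=c_2L_-+\tau$. Solve the Cauchy problem with the extended data.

Both coefficients are positive, so Section 6.1 applies on each half. It gives a 1-shock from the right and a 2-shock from the left, which meet at the origin. Reflect the left half, and use $(\hat w,\hat z)=(-z,-w)$ as its Riemann invariants. Continuity across $x=0$ for $t>0$ then means
$$z^-=-\hat w^-,\qquad \hat z^-=-w^-.$$

Apply Section 6.3, with $\kappa=-1$, on the product of the two sets $\mathcal X$. The only change is that $\beta(w^-(t_1,0))$ is replaced by $-\hat w^-(t_1,0)$ on the right half, and symmetrically on the left. These traces satisfy (6.3), which is all that the estimates used.

A fixed point gives an entropy solution away from the origin. It is bounded, so it is also a solution across that point. The two halves reach $\bar u$ after the total times $(c_1+c_2)L_\pm+5\tau$, that is, $T_2+5\tau$ and $T_1+5\tau$. This proves (b). ∎

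## References

1. F. Ancona, G. M. Coclite, On the attainable set for Temple class systems with boundary controls, *SIAM J. Control Optim.* 43 (2005), 2166–2190.
2. F. Ancona, A. Marson, Asymptotic stabilization of systems of conservation laws by controls acting at a single boundary point, *Contemp. Math.* 426 (2007), 1–43.
3. A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford University Press, 2000.
4. A. Bressan, G. M. Coclite, On the boundary control of systems of conservation laws, *SIAM J. Control Optim.* 41 (2002), 607–622.
5. R. M. Colombo, G. Guerra, On general balance laws with boundary, *J. Differential Equations* 248 (2010); arXiv:0810.5246.
6. O. Glass, On the controllability of the 1-D isentropic Euler equation, *J. Eur. Math. Soc.* 9 (2007), 427–486.
7. O. Glass, On the controllability of the non-isentropic 1-D Euler equation, *J. Differential Equations* 257 (2014); arXiv:1304.4090.
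8. L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997, Chapter IV.
9. T. Li, B. Rao, Exact boundary controllability for quasi-linear hyperbolic systems, *SIAM J. Control Optim.* 41 (2003), 1748–1755.
10. T. Li, L. Yu, One-sided exact boundary null controllability of entropy solutions to a class of hyperbolic systems of conservation laws, *J. Math. Pures Appl.* 107 (2017), 1–40.
11. T. Li, L. Yu, Local exact one-sided boundary null controllability of entropy solutions to a class of hyperbolic systems of balance laws, arXiv:1711.08582.
12. E. Michael, Continuous selections I, *Ann. of Math.* 63 (1956), 361–382.
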